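# The ensemble Kalman filter converges uniformly in time and dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the ensemble Kalman filter, without inflation, localization or resampling, is exponentially stable in $L^p$ and converges to the Kalman filter at rate $N^{-1/2}$, uniformly in time. We assume only bounded coefficients, stabilizability and detectability. The result covers perturbed-observation and square-root filters, in discrete and continuous time. The ensemble size need only exceed a multiple of an effective dimension $r$, which may be far below the state dimension. The threshold $N\asymp r$ is sharp, and so are the error rates in discrete time. For near-linear models we obtain a time-uniform error bound relative to the true nonlinear filter.

## 1. Introduction

The ensemble Kalman filter (EnKF) replaces the covariance in the Kalman gain by the sample covariance $P_t$ of $N+1$ interacting particles in $\mathbb R^d$. Its error solves a linear equation with random coefficients. In continuous time the drift matrix is $A-P_tS$, where $A$ is the signal drift and $S$ is the observation information matrix.

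Bishop and Del Moral [1] studied the propagator $\mathcal E_{s,t}$ of such equations. They assumed a negative logarithmic norm for the limiting drift and sub-Gaussian moment bounds for the random drift. They obtained exponential decay of the moments of $\mathcal E_{s,t}$ for $t-s$ up to order $\log N$. Such hypotheses cannot give all time horizons: the scalar drift $-1+\epsilon g$, with $g$ standard Gaussian, has $\mathbb E\,\mathcal E_{0,t}=e^{-t+\epsilon^2t^2/2}$.

The underlying question is whether the EnKF is stable and accurate for all time under the classical conditions for stability of the Kalman filter, and with an ensemble smaller than $d$. The best previous results we know are the following; see also the survey [3].

- Del Moral and Tugaut [6] proved time-uniform convergence for stable, fully observed signals. Unstable scalar signals are treated in [4, 5].
- For unstable multivariate signals, Bishop and Del Moral [2] proved time-uniform estimates for the covariance when $S\succ0$, with constants depending on $d$.
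- Del Moral, Nasri and Rémillard [7] proved time-uniform estimates for the covariance and gain in discrete time, with nondegenerate model noise and $N>d+1$.
- Majda and Tong [9] proved tracking bounds for $N\ll d$, for a filter modified by inflation and projection.
- Cheng, Sanz-Alonso and Waniorek [8] proved time-uniform accuracy in terms of an effective dimension for the square-root filter without model noise. There the only sampling error is that of the initial ensemble.
- Calvello, Monmarché, Stuart and Vaes [10] compared the EnKF with the true filter in near-linear models, on finite time horizons.

Theorem 1 answers the question affirmatively. To our knowledge, its conclusions on the propagator and the mean are new for general stabilizable and detectable models, even with $d$ fixed and $N$ arbitrarily large. Theorem 2 is a time-uniform counterpart of [10]. We do not treat unstable models without model noise, which are not stabilizable, so our results and [8] are complementary.

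**Method.** On an infinite horizon, $P_t$ makes rare large excursions, and we must bound the growth of $\mathcal E$ during them. The classical Lyapunov function $z'P^{-1}z$ is unavailable when $N<d$. We regularize it to $v=z'(P+G)^{-1}z$, but $v$ is still poorly controlled during excursions. The key observation is that $v\det(P+G)$ is a cofactor, hence log-concave in $P$. After normalization, its $L^p$ norm grows by at most $e^{Cr}$ per unit time, however large $P$ is. Excursions cost a factor $e^{-cN}$ per unit time in probability, and this wins when $N\ge C_pr$.

## 2. Setting and results

We write $|\cdot|$ for Euclidean and operator norms, $|\cdot|_F$ for the Frobenius norm, and $\|U\|_p=(\mathbb E|U|^p)^{1/p}$. A prime denotes transposition. Time indices on coefficients are often omitted.

### The model

We consider either of
$$X_{t+1}=A_tX_t+B_tW_t,\qquad Y_t=H_tX_t+V_t,$$
$$dX_t=A_tX_t\,dt+B_t\,dW_t,\qquad dY_t=H_tX_t\,dt+dV_t .$$
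The coefficients are deterministic and measurable. The noises are independent standard Gaussian sequences or Brownian motions, independent of $X_0\sim\mathcal N(\bar m_0,\bar P_0)$. Put $R=BB'$ and $S=H'H$.

**Assumption (A).** There are $\Lambda\ge2$ and matrices $T_t,\tilde T_t$ such that $A_t,B_t,H_t,T_t,\tilde T_t,\bar P_0$ have norm at most $\Lambda$, and the propagators of $A-BT$ and $A-\tilde TH$ from time $s$ to time $t\ge s$ have norm at most $\Lambda e^{-(t-s)/\Lambda}$.

This is uniform stabilizability and detectability, cf. [12]. For constant coefficients it says exactly that $(A,B)$ is stabilizable and $(A,H)$ is detectable. The *effective dimension* is
$$r=2+\operatorname{tr}\bar P_0+\sup_t\operatorname{tr}R_t .$$
**Throughout, $c,C>0$ depend only on $\Lambda$, and $C_p$ depends only on $p$ and $\Lambda$.** Their values may change from line to line.

For $P\succeq0$ define, in discrete time,
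$$K(P)=PH'(I+HPH')^{-1},\quad L(P)=AK(P),\quad \Phi(P)=A(I+PS)^{-1}PA'+R,$$
and in continuous time,
$$L(P)=PH',\qquad \Phi(P)=AP+PA'+R-PSP .$$
In both cases put $F(P)=A-L(P)H$.

The law of $X_t$ given the observations before $t$ is $\mathcal N(\bar m_t,\bar P_t)$. Here $\bar P_{t+1}=\Phi(\bar P_t)$, respectively $\partial_t\bar P_t=\Phi(\bar P_t)$, and $\bar m$ solves the Kalman equation with gain $L(\bar P_t)$.

### The filters

The particles $\xi^1,\dots,\xi^{N+1}$ start from independent copies of $X_0$ and use independent copies $W^i,V^i$ of the noises. Their sample mean is $m_t$, and
$$P_t=N^{-1}\sum_i(\xi^i_t-m_t)(\xi_t^i-m_t)'.$$

In discrete time, $\xi^i_{t+1}=A\hat\xi^i_t+BW^i_t$. The *perturbed-observation filter* ($\kappa=1$) takes
$$\hat\xi_t^i=\xi_t^i+K(P_t)(Y_t-H\xi_t^i-V_t^i).$$
In a *square-root filter* ($\kappa=0$), the $\hat\xi^i_t$ have sample mean $m_t+K(P_t)(Y_t-Hm_t)$ and sample covariance $(I+P_tS)^{-1}P_t$. Their deviations from the mean are measurable functions of the previous deviations.

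In continuous time the two filters are
$$d\xi^i=A\xi^i\,dt+B\,dW^i+PH'\,(dY-H\xi^i\,dt-dV^i)\qquad(\kappa=1),$$
$$d\xi^i=A\xi^i\,dt+B\,dW^i+PH'\,\big(dY-\tfrac12H(\xi^i+m)\,dt\big)\qquad(\kappa=0).$$

Let $\mathcal E_{s,t}$ be the propagator of the random matrices $F(P_\tau)$. For $\kappa=1$, let $\bar\xi^i$ solve the equation of $\xi^i$, with the same initial value and noises, but with $\bar P$ in place of $P$. The vectors $\bar\xi^i_t-\bar m_t$ are independent $\mathcal N(0,\bar P_t)$ variables, independent of $(X,Y)$.

**Theorem 1.** *Assume (A). Let $p\ge2$ and $N\ge C_pr$. For each of the four filters and all $0\le s\le t$:*

*(a)* $\ \|\mathcal E_{s,t}\|_p\le C_p\,e^{-c(t-s)}$;

*(b)* $\ \|P_t-\bar P_t\|_p\le C_p\sqrt{r/N}\ $ *and* $\ \big\||P_t-\bar P_t|_F\big\|_p\le C_p\,r/\sqrt N$;

*(c)* $\ \|m_t-\bar m_t\|_p\le C_p\,r/\sqrt N$;

*(d) if $\kappa=1$, then* $\ \|\xi^i_t-\bar\xi^i_t\|_p\le C_p\,r/\sqrt N$.

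In particular, by orthogonality of the Kalman error,
$$\mathbb E|m_t-X_t|^2\le\operatorname{tr}\bar P_t+Cr^2/N\quad\text{for all }t.$$

Next consider the discrete-time nonlinear model
$$X_{t+1}=AX_t+B\big(f_t(X_t)+W_t\big),\qquad Y_t=HX_t+h_t(X_t)+V_t,\tag{1}$$
where $f_t,h_t$ are measurable and $|f_t|,|h_t|\le\epsilon$. Put $y^i=H\xi^i_t+h_t(\xi^i_t)$. The standard EnKF for (1) is
$$\hat\xi_t^i=\xi_t^i+P^{\xi y}(I+P^{yy})^{-1}(Y_t-y^i-V_t^i),\qquad \xi_{t+1}^i=A\hat\xi_t^i+B\big(f_t(\hat\xi_t^i)+W_t^i\big),$$
where $P^{\xi y}$ and $P^{yy}$ are sample covariances. Let $\mu_t$ be the true law of $X_t$ given $Y_0,\dots,Y_{t-1}$.

**Theorem 2.** *Assume (A), $\epsilon\le c$ and $N\ge Cr$. For every 1-Lipschitz $\varphi:\mathbb R^d\to\mathbb R$,*
$$\sup_t\Big\|\frac1{N+1}\sum_i\varphi(\xi^i_t)-\mu_t(\varphi)\Big\|_2\le C\Big(\frac r{\sqrt N}+\epsilon\sqrt r\Big).$$
*The same bound holds for $\|m_t-\int x\,\mu_t(dx)\|_2$.*

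The discrete-time error bounds also hold for the analysis ensemble $\hat\xi_t$ and the law of $X_t$ given $Y_0,\dots,Y_t$. To see this, replace $(A_t,B_t)$ by $(I,0)$ at the single time $t$. This preserves (A), with a constant depending only on $\Lambda$.

**Proposition 3 (sharpness).**

*(i) Suppose the coefficients are constant and $\bar P_0=0$. If $\mathcal E_{0,t}\to0$ in probability for some $N$, then (A) holds.*

*(ii) Let $B=H=\bar P_0=I_d$, with $A=2I$ in discrete time and $A=I$ in continuous time. Then (A) holds with an absolute $\Lambda$, and $r=2d+2$. If $N\le d/10$, then $\mathbb E|m_t-X_t|^2\ge de^{t/2}$ for $t\ge1$.*

*(iii) In that discrete-time example, for $N\ge Cd$ and $t\ge2$, the bounds (b) and (c) with $p=2$ are attained up to constants.*

### A common framework

In discrete time we prove a slightly more general result. Let $\mathcal F_t$ be generated by the initial data and all noises before time $t$. At each time $t\ge0$, after the initial draw or the forecast step, we allow arbitrary $\mathcal F_t$-measurable vectors of norm at most $\epsilon\le c$ to be added to $X_t$ and to each $\xi^i_t$. The processes $\bar m,\bar\xi^i$ still follow the unperturbed recursions, fed with the actual observations. In continuous time, $\epsilon=0$.

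Put $\alpha=\sqrt{r/N}+\epsilon$. Sections 3–5 prove Theorem 1 in this framework, with $\sqrt{r/N}$ replaced by $\alpha$ and $r/\sqrt N$ replaced by $\alpha\sqrt r$.

## 3. The deterministic Riccati flow

Let $\phi_{s,t}(P)$ be the Riccati flow started from $P$ at time $s$. Let $E_{s,t}(P)$ be the propagator of $F(\phi_{s,\tau}(P))$, and put $\bar E_{s,t}=E_{s,t}(\bar P_s)$. Subtracting two Riccati equations gives the classical identity
$$\phi_{s,t}(P)-\phi_{s,t}(Q)=E_{s,t}(P)(P-Q)E_{s,t}(Q)'.\tag{2}$$
By optimality of the Kalman gain, $\phi_{s,t}(P)$ is dominated by the error covariance obtained with any other gain. The gains $\tilde T$ and $L(\bar P)$ give
$$|\phi_{s,t}(P)|\le C\big(1+e^{-(t-s)/\Lambda}|P|\big),\qquad \phi_{s,t}(P)\preceq\bar E_{s,t}P\bar E_{s,t}'+\bar P_t.\tag{3}$$

**Lemma 4.** *There are deterministic matrices $cI\preceq G_t\preceq CI$, Lipschitz in $t$, for which*
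$$v_t(z,P)=z'(P+G_t)^{-1}z,\qquad \ell_t(P)=\log\det(I+G_t^{-1}P)$$
*have the following properties. In discrete time,*
$$v_{t+1}(F(P)z,\Phi(P))\le e^{-c/(1+|\Phi(P)|)}v_t(z,P),\qquad \ell_{t+1}(\Phi(P))\le\ell_t(P)+Cr-\log\det(I+PS).$$
*In continuous time, along $\dot z=F(P)z$ and $\dot P=\Phi(P)$,*
$$\dot v\le-cv/(1+|P|),\qquad \dot\ell\le Cr-\operatorname{tr}(PS).$$

*Proof.* Put $\tilde A=A-BT$. Let $\Gamma_0=I$ and $\Gamma_{t+1}=\tilde A\Gamma_t\tilde A'+I$, respectively $\dot\Gamma=\tilde A\Gamma+\Gamma\tilde A'+I$. By (A), $cI\preceq\Gamma_t\preceq CI$.

Expand $A=\tilde A+BT$. As quadratic forms in $x$, the terms containing $B$ are at most $C|x||B'x|\le\frac12|x|^2+Cx'Rx$. Hence
$$A\Gamma_tA'\preceq\Gamma_{t+1}-\tfrac12I+CR,\qquad\text{respectively}\qquad A\Gamma+\Gamma A'\preceq\dot\Gamma-\tfrac12I+CR.$$
Set $G=\eta\Gamma$ and $\hat G=G(I-SG)^{-1}$. Both $\hat G-G$ and $GSG$ are $O(\eta^2)$. So for a small constant $\eta$ we have $HGH'\preceq\frac12I$ and $R_G\succeq cI$, where
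$$R_G=G_{t+1}+R-A\hat G_tA',\qquad\text{respectively}\qquad R_G=\dot G+R-AG-GA'-GSG.$$
Write $D=P+G_t$ and $F=F(P)$.

*Continuous time.* Direct expansion gives $\dot D=FD+DF'+DSD+R_G$. With $y=D^{-1}z$,
$$\dot v=-y'(DSD+R_G)y\le-cv/|D|.$$
The same expansion shows that $\dot\ell+\operatorname{tr}(PS)$ equals $\operatorname{tr}(D^{-1}R_G)$ plus terms independent of $P$. It is therefore largest at $P=0$, where it equals $\operatorname{tr}(G^{-1}R)\le Cr$.

*Discrete time.* Put $J=(I+PS)^{-1}$, $\hat P=JP$ and $\hat D=\hat P+\hat G$. Multiplying out gives $\hat D=JD(I-SG)^{-1}$. Therefore
$$\hat D-JDJ'=\hat DSDJ'=\hat D(S-SGS)\hat D\succeq0 .$$
So $\tilde D:=\Phi(P)+G_{t+1}=A\hat DA'+R_G\succeq FDF'+cI$. This implies $F'\tilde D^{-1}F\preceq(1-c/|\tilde D|)D^{-1}$, which gives the first claim.

Since $A'(G_{t+1}+R)^{-1}A\preceq\hat G^{-1}$,
$$\ell_{t+1}(\Phi(P))\le\ell_{t+1}(R)+\log\frac{\det\hat D}{\det\hat G}=\ell_{t+1}(R)+\ell_t(P)+\log\det J.$$
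Finally, $\ell_{t+1}(R)\le C\operatorname{tr}R$. ∎

By Lemma 4 and (3),
$$v_t\big(E_{s,t}(P)z,\phi_{s,t}(P)\big)\le e^{-c(t-s)/(1+|P|)}\,v_s(z,P).\tag{4}$$
After a time $\Lambda\log(1+|P|)$ the flow is bounded by $C$, and $v$ then decays at a fixed rate, which we may take below $1/\Lambda$. Thus
$$|E_{s,t}(P)|\le C(1+|P|)\,e^{-c(t-s)}.\tag{5}$$

Let $Q_\tau\succeq0$ be any family of matrices, and fix $t$. For integers $-1\le j<t$ write $j^+=\min(j+1,t)$. Put $Q_{-1}=0$, $\delta_{-1}=Q_0-\bar P_0$, and $\delta_j=Q_{j^+}-\phi_{j,j^+}(Q_j)$ for $j\ge0$. Telescoping $\phi_{j,t}(Q_j)$ and using (2) and (5) gives, in any unitarily invariant norm $|\cdot|_\bullet$,
$$|Q_t-\bar P_t|_\bullet\le C\sum_{-1\le j<t}e^{-c(t-j)}(1+|Q_j|)(1+|Q_{j^+}|)\,|\delta_j|_\bullet .\tag{6}$$
Take $Q\equiv0$ and the trace norm. Since $\operatorname{tr}\phi_{j,j^+}(0)\le Cr$, this and (3) give
$$\operatorname{tr}\bar P_t\le Cr,\qquad|\bar P_t|\le C.\tag{7}$$

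## 4. Three estimates over one time step

Write $\|\cdot\|_{q|s}$ for the $L^q$ norm conditional on $\mathcal F_s$. Put
$$\Delta_t=P_t-\bar P_t,\qquad \Sigma_t=R+\kappa L(P_t)L(P_t)'.$$
We first record the covariance dynamics, cf. [2, 7].

In continuous time, Itô's formula gives, for symmetric $U$,
$$dP=\Phi(P)\,dt+dM,\qquad d\langle\operatorname{tr}(UM)\rangle=\tfrac4N\operatorname{tr}(UPU\Sigma)\,dt,\tag{8}$$
where $M$ is a continuous local martingale. The drift of $\operatorname{tr}P$ is at most $C(\operatorname{tr}P+r)$, so $P$ does not explode. Given $P$, the particle equations are linear, so the filter exists for all time.

In discrete time, let $O$ be an $(N+1)\times N$ matrix with orthonormal columns orthogonal to $(1,\dots,1)'$. Put $Z_t=N^{-1/2}[\xi^1_t,\dots,\xi^{N+1}_t]\,O$, so that $P_t=Z_tZ_t'$. Then
$$Z_{s+1}=Z^\circ+\Pi,\quad Z^\circ=Z_-+N^{-1/2}\Xi,\quad Z_-Z_-'+\Sigma_s=\Phi(P_s),\quad|\Pi|_F\le2\epsilon .\tag{9}$$
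Here $Z_-$ is $\mathcal F_s$-measurable, and the $N$ columns of $\Xi$ are conditionally independent $\mathcal N(0,\Sigma_s)$ vectors. For $\kappa=1$, $Z_-=F(P_s)Z_s$. For $\kappa=0$, it is $A$ times the corresponding matrix for $\hat\xi_s$. Put $P^\circ=Z^\circ Z^{\circ\prime}$.

In both time settings, the initial ensemble also has the form (9), with $Z_-=0$ and with $\bar P_0$ in place of both $\Sigma_s$ and $\Phi(P_s)$.

### Averaging over directions

We pass from scalar to matrix estimates by Gaussian averaging, a device related to the variational method in [13]. For symmetric $U$ and a standard Gaussian vector $g$, put
$$[U]=r^{-1}\big(\mathbb E_g|g'Ug|^r\big)^{1/r},\qquad |U|_*=|U|+r^{-1/2}|U|_F .$$
Then
$$|U|_*\le C[U],\qquad\text{and for }U\succeq0,\qquad \operatorname{tr}U/r\le[U]\le C\big(|U|+\operatorname{tr}U/r\big).\tag{10}$$
For the first bound, let $\tilde g$ be an independent copy of $g$, and let $\gamma_r\asymp\sqrt r$ be the $L^r$ norm of a standard Gaussian. Polarization gives
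$$\|g'Ug\|_r\ge\|g'U\tilde g\|_r\ge\gamma_r\max(|U|_F,\gamma_r|U|).$$
The other bounds follow from Jensen's inequality and Gaussian concentration of $|U^{1/2}g|$. Comparing eigenvalues also gives $[QUQ']\le|Q|^2[U]$ for $U\succeq0$.

For random $U$ and $q\ge r$, Minkowski's integral inequality gives
$$\big\|[U]\big\|_{q|s}\le r^{-1}\big(\mathbb E_g\|g'Ug\|_{q|s}^r\big)^{1/r}.\tag{11}$$

With $\bar D_t=\bar P_t+G_t$, define the *size* of the ensemble covariance by
$$u_t=1+\big[\bar D_t^{-1/2}P_t\bar D_t^{-1/2}\big]\ \asymp\ 1+|P_t|+\operatorname{tr}P_t/r .$$

**Lemma 5 (size).** *There are constants $\theta\in[\frac12,1)$ and $b$ such that, for $r\le q\le cN$ and $s\le t\le s+1$,*
$$\|u_{s+1}\|_{q|s}\le\max(\theta u_s,\,b/2),\qquad \|u_t\|_{q|s}\le Cu_s,\qquad\|u_t\|_q\le b/2 .$$

*Proof.* In discrete time, $x'P^\circ x$ has the conditional law of $|a+N^{-1/2}\sigma g|^2$. Here $g$ is standard Gaussian in $\mathbb R^N$ and $|a|^2+\sigma^2=x'\Phi(P_s)x$. Gaussian and chi-square moment bounds give, for $q\le N$,
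$$\|x'(P^\circ-\Phi(P_s))x\|_{q|s}\le C\sqrt{q/N}\;x'\Phi(P_s)x.\tag{12}$$
Also $P_{s+1}\preceq(1+\eta)P^\circ+(1+\eta^{-1})\Pi\Pi'$ for every $\eta>0$.

In continuous time, put $x_\tau=\bar E_{\tau,t}'x$ and
$$\beta_\tau=x_\tau'(R+\bar PS\bar P)x_\tau,\qquad \psi_\tau=|H\Delta_\tau x_\tau|^2,\qquad a_\tau=x_\tau'P_\tau x_\tau+2\int_\tau^t\beta .$$
By (8), $a$ has drift $-(\beta+\psi)$. Since $x_\tau'\Sigma x_\tau\le2(\beta+\psi)$, its quadratic variation has rate at most $8a(\beta+\psi)/N$. Hence $a^q$ is a nonnegative local supermartingale for $2\le q\le N/4$. As $\int_s^t\beta\le x'\bar P_tx$,
$$\|x'P_tx\|_{q|s}\le x'\big(\bar E_{s,t}P_s\bar E_{s,t}'+2\bar P_t\big)x.\tag{13}$$

By (4), $|\bar D_t^{-1/2}\bar E_{s,t}\bar D_s^{1/2}|^2\le e^{-c(t-s)}$. Apply (11) to (12) or (13), and use (3) and (7). Taking $\eta$ and $q/N$ small gives
$$\|u_{s+1}\|_{q|s}\le\rho u_s+C\quad\text{with a constant }\rho<1,$$
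as well as $\|u_t\|_{q|s}\le Cu_s$. In the same way, $\|u_0\|_q\le C$. Iteration bounds $\sup_t\|u_t\|_q$. Take $\theta=(1+\rho)/2$ and $b$ large. ∎

Put $\delta_{s,t}=P_t-\phi_{s,t}(P_s)$. By (3), (7) and (10), we always have
$$|\delta_{s,t}|_*\le C(u_s+u_t).\tag{14}$$

**Lemma 6 (fluctuations).** *For each $s$ there is a random variable $\zeta_s\ge0$ such that, on $\{u_s\le2b\}$, for $r\le q\le cN$ and $s\le t\le s+1$:*

*(i)* $\|\zeta_s\|_{q|s}\le C(\sqrt{q/N}+\epsilon)$;

*(ii)* $|\delta_{s,t}|_*\le Cu_t\zeta_s$;

*(iii) if $\zeta_s\le c$, then* $|\delta_{s,t}|+|\mathcal E_{s,t}-E_{s,t}(P_s)|\le C\zeta_s$.

*Proof.* In discrete time take $\zeta_s=|\delta_{s,s+1}|_*$. Then (ii) and (iii) are immediate. Part (i) follows from (10)–(12) and the bound $|P_{s+1}-P^\circ|_F\le C\epsilon(1+|P^\circ|)$.

In continuous time take $\zeta_s=\sup_{s\le t\le s+1}|M_t-M_s|_*$. By (8),
$$d\langle x'Mx\rangle_\tau\le CN^{-1}u_\tau\,\big(x'(P_\tau+R)x\big)^2\,d\tau.$$
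Put $Q_\tau=\bar E_{s,\tau}P_s\bar E_{s,\tau}'+2\bar P_\tau+R_\tau$, so that $[Q_\tau]\le C$. The Burkholder–Davis–Gundy (BDG) inequality for continuous martingales holds in $L^q$ with constant $C\sqrt q$ [14]. With Hölder's inequality, Lemma 5 and (13), it gives
$$\|x'(M_{s+1}-M_s)x\|_{q|s}^2\le\frac{Cq}N\int_s^{s+1}(x'Q_\tau x)^2\,d\tau .$$
Now (10), (11), Minkowski's inequality and Doob's inequality give (i).

Write $\delta=\delta_{s,\tau}$ and $\tilde F=F(\phi_{s,\tau}(P_s))$, so that $|\tilde F|\le C$. Then
$$\delta_{s,t}=M_t-M_s+\int_s^t(\tilde F\delta+\delta\tilde F'-\delta S\delta)\,d\tau .$$
Until $|\delta|$ reaches 1, Gronwall's lemma gives $|\delta|_*\le C\zeta_s$. If $\zeta_s\le c$, this therefore holds on the whole interval. That proves (ii) in this case, and a second use of Gronwall's lemma gives (iii). If $\zeta_s>c$, then (ii) follows from (14). ∎

**Proof of Theorem 1(b).** Lemma 5 with $q=cN$ gives $\mathbb P(u_s>2b)\le4^{-cN}$. Use (14) on this event and Lemma 6 on its complement. For $t\le s+1$, Hölder's inequality gives
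$$\big\||\delta_{s,t}|_*\big\|_q\le C\big(\sqrt{q/N}+\epsilon+e^{-cN/q}\big)\le C\big(\sqrt{q/N}+\epsilon\big).$$
The discrete-time argument of Lemma 6 gives the same bound for $\Delta_0$. Apply (6) with $Q=P$, then Hölder's inequality and Lemma 5:
$$\sup_t\big\||\Delta_t|_*\big\|_q\le C\big(\sqrt{q/N}+\epsilon\big)\qquad(r\le q\le cN).\tag{15}$$
Take $q=\max(p,r)$. ∎

The third estimate holds however large $P_s$ is. Put $r_\epsilon=r+\epsilon\sqrt N$. For an $\mathcal F_s$-measurable vector $z$, write
$$z_t=\mathcal E_{s,t}z,\qquad v_t=v_t(z_t,P_t),\qquad \ell_t=\ell_t(P_t).$$
Note that $0\le\ell_t\le\operatorname{tr}(G_t^{-1}P_t)\le Cru_t$.

**Lemma 7 (cofactor estimate).** *For $1\le p\le N/8$ and $s\le t\le s+1$,*
$$\|v_te^{\ell_t}\|_{p|s}\le e^{Cr_\epsilon}v_se^{\ell_s},\qquad \|e^{\ell_t}\|_{p|s}\le e^{Cr_\epsilon}e^{\ell_s},\qquad\|e^{\ell_0}\|_p\le e^{Cr_\epsilon}.$$

*Proof. Continuous time.* Assume $z\ne0$, and put $D=P+G$ and $\Psi=\log v+\ell$. If the columns of $Q$ form an orthonormal basis of $z^\perp$, Cramer's rule gives
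$$(z'D^{-1}z)\det D=|z|^2\det(Q'DQ).$$
So, for fixed $z$ and $G$, the function $\Psi$ is concave in $P$. The processes $z_t$ and $G_t$ have finite variation, so the second-order Itô term of $\Psi$ is nonpositive. By Lemma 4,
$$d\Psi\le\big(Cr-\operatorname{tr}(PS)\big)dt+\operatorname{tr}(U\,dM),\qquad U=D^{-1}-D^{-1}z_tz_t'D^{-1}/v_t .$$
The matrix $D^{1/2}UD^{1/2}$ is an orthogonal projection. Hence $UPU\preceq UDU=U\preceq D^{-1}$. Using also $PD^{-1}P\preceq P$,
$$d\langle\Psi\rangle\le\tfrac4N\operatorname{tr}(D^{-1}\Sigma)\,dt\le\tfrac4N\big(Cr+\operatorname{tr}(PS)\big)dt .$$
Thus $\exp(p\Psi_t-2pCrt)$ is a local supermartingale for $p\le N/2$. This proves the first bound. The second follows in the same way, with $\Psi=\ell$ and $U=D^{-1}$.

*Discrete time.* Put $\tilde D=\Phi(P_s)+G_{s+1}$ and $D^\circ=P^\circ+G_{s+1}$. Let $0<\lambda_1\le\dots\le\lambda_d$ be the eigenvalues of $\tilde D^{-1}D^\circ$, and put $\chi=\sum_i(\lambda_i-1)$.

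Replacing $\Phi(P_s)$ by $P^\circ$ multiplies $e^\ell$ by $\prod_i\lambda_i\le e^\chi$. It multiplies $v$ by at most $1/\lambda_1$, and hence multiplies $ve^\ell$ by at most
$$\prod_{i\ge2}\lambda_i\le e^{1+\chi}.$$

Let $\beta_i\in[0,1]$ be the eigenvalues of $\tilde D^{-1}\Sigma_s$, and let $\beta$ be their sum. By (9), $\chi=\chi_1+\chi_2$, where, conditionally on $\mathcal F_s$:

- $\chi_1=2N^{-1/2}\operatorname{tr}(Z_-'\tilde D^{-1}\Xi)$ is centered Gaussian. Its variance is at most $4\beta/N$, because $Z_-Z_-'\preceq\tilde D$.
- $\chi_2$ has the law of $N^{-1}\sum_{j\le N}\sum_i\beta_i(g_{ij}^2-1)$, with independent standard Gaussians $g_{ij}$.

For $0\le\lambda\le\frac14$ we have $\mathbb Ee^{\lambda(g_{ij}^2-1)}\le e^{2\lambda^2}$. So the Cauchy–Schwarz inequality gives $\|e^\chi\|_{p|s}\le e^{8p\beta/N}\le e^\beta$.

With $\hat P=(I+P_sS)^{-1}P_s$, we have $L(P_s)=A\hat PH'$ and $A\hat PA'\preceq\tilde D$. Therefore
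$$\beta\le Cr+\operatorname{tr}(H\hat PH')\le Cr+\log\det(I+P_sS),$$
where the last step uses $x/(1+x)\le\log(1+x)$. The log-determinant cancels the one in Lemma 4. This proves the first two bounds with $P^\circ$ in place of $P_{s+1}$.

It remains to add $\Pi$. We have $D^\circ\preceq C(P_{s+1}+G_{s+1})$, so $v$ grows by at most a constant factor. The matrix $(D^\circ)^{-1}Z^\circ$ has $N$ columns and norm at most $C$. By concavity, $\ell$ grows by at most
$$2|(D^\circ)^{-1}Z^\circ|_F|\Pi|_F+C|\Pi|_F^2\le C\epsilon\sqrt N.$$

The same computation applies to the initial ensemble, where $\beta+\ell_0(\bar P_0)\le Cr$. It gives the third bound in both time settings. ∎

## 5. Stability of the random propagator

**Proposition 8.** *Let $p\ge2$, $N\ge C_pr$ and $\epsilon\le c$. For every $\mathcal F_s$-measurable matrix $U$ with $d$ rows,*
$$\big\||\mathcal E_{s,t}U|_F\big\|_p\le Ce^{-c(t-s)}\big\||U|_F\big\|_{4p}.$$

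*Proof.* We use a weighted Lyapunov function, in the spirit of [15]. Let $C_0$ be a constant for which Lemma 7 holds and such that $\ell_t\le C_0r_\epsilon$ whenever $u_t\le2b$. For a large constant $k$, to be chosen depending only on $\Lambda$, put
$$n=kr_\epsilon,\qquad q=2pn,\qquad \sigma=e^{2C_0r_\epsilon}\theta^n,$$
$$w_t=e^{\ell_t}(u_t/b)^n,\qquad\Theta_t=v_t(1+w_t).$$
By taking $k$ large we make $\sigma$ as small as we wish, uniformly in $r_\epsilon\ge2$. Once $k$ is fixed, the condition $N\ge C_pr$ makes $q/N$ as small as we wish.

*Step 1: the weighted term.* By Hölder's inequality and Lemmas 5 and 7,
$$\|v_{s+1}w_{s+1}\|_{p|s}\le e^{C_0r_\epsilon}\,v_se^{\ell_s}\max(\theta u_s/b,\tfrac12)^n\le\sigma\Theta_s.\tag{16}$$
Indeed, if the first entry attains the maximum, the middle expression is at most $\sigma v_sw_s$. Otherwise $u_s\le b$, and it is at most $\sigma v_s$.

The same argument without $v$ gives $\|w_{s+1}\|_{p|s}\le\sigma(1+w_s)$. For $s\le1$, the same lemmas give $\|w_s\|_p\le e^{2C_0r_\epsilon}2^{-n}\le\sigma$. If $\sigma\le\frac12$, induction gives $\sup_s\|w_s\|_p\le1$. The weight does not depend on $p$, so after increasing $C_p$,
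$$\sup_s\|w_s\|_{2p}\le1.\tag{17}$$

*Step 2: the unweighted term.* Let $s\le t\le s+1$. On $\{u_s>2b\}$, Lemma 7 and $\ell_t\ge0$ give
$$\|v_t\|_{p|s}\le e^{C_0r_\epsilon}v_se^{\ell_s}\le e^{C_0r_\epsilon}2^{-n}v_sw_s\le\sigma\Theta_s.$$

On $\{u_s\le2b\}$ we have $v_s\asymp|z_s|^2$. By (4) and Lemma 6(iii), there are $\eta>0$ and $\gamma\in(0,\frac13)$, depending only on $\Lambda$, such that
$$\zeta_s\le\eta\quad\Longrightarrow\quad v_t\le2v_s\ \text{ and }\ v_{s+1}\le(1-3\gamma)v_s .$$
When $q/N$ and $\epsilon$ are small, Lemma 6(i) gives $\mathbb P(\zeta_s>\eta\mid\mathcal F_s)\le2^{-q}$. Hölder's inequality and Lemma 7 then give
$$\|v_t1_{\{\zeta_s>\eta\}}\|_{p|s}\le e^{2C_0r_\epsilon}\,2^{-q/(2p)}\,v_s\le\sigma v_s .$$

*Step 3: iteration.* Choose $k$ so that $\sigma\le\gamma$. By (16) and Step 2, on the whole probability space,
$$\|\Theta_{s+1}\|_{p|s}\le(1-\gamma)\Theta_s,\qquad \|v_t\|_{p|s}\le3\Theta_s\quad(s\le t\le s+1).$$
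Iterating, for all $t\ge s$,
$$\|v_t\|_{p|s}\le Ce^{-c(t-s)}|z|^2(1+w_s).$$
Sum this over the columns $z$ of $U$, and use $|z_t|^2\le Cu_tv_t$. Hölder's inequality gives
$$\big\||\mathcal E_{s,t}U|_F\big\|_p^2\le Ce^{-c(t-s)}\,\|u_t\|_p\,\|1+w_s\|_{2p}\,\big\||U|_F\big\|_{4p}^2 .$$
Conclude with Lemma 5 and (17). ∎

Put $\tilde H=H'(I+H\bar PH')^{-1}$ in discrete time and $\tilde H=H'$ in continuous time. Then $|\tilde H|\le\Lambda$, and
$$L(P)-L(\bar P)=F(P)\Delta\tilde H,\qquad\text{respectively}\qquad L(P)-L(\bar P)=\Delta\tilde H.\tag{18}$$

**Proof of Theorem 1(a).** By (18) and variation of constants,
$$\mathcal E_{s,t}=\bar E_{s,t}-\int_s^t\mathcal E_{\tau,t}\,\Delta_\tau\tilde HH\,\bar E_{s,\tau}\,d\tau.\tag{19}$$
In discrete time the integral means the sum over $s\le\tau<t$. For a small constant $\eta$,
$$|\mathcal E_{\tau,t}\Delta_\tau|\le\eta|\mathcal E_{\tau,t}|+|\mathcal E_{\tau,t}U_\tau|_F,\qquad U_\tau=\Delta_\tau1_{\{|\Delta_\tau|>\eta\}}.$$
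When $r/N$ and $\epsilon$ are small enough, (15) with $q=8pr$ gives $\mathbb P(|\Delta_\tau|>\eta)\le2^{-8pr}$. Therefore $\||U_\tau|_F\|_{4p}\le C\sqrt r\,2^{-r}\le C$.

Decrease the rate $c$ in Proposition 8 so that $|\bar E_{s,t}|\le Ce^{-2c(t-s)}$, and put
$$a=\sup_{s\le t}e^{c(t-s)}\|\mathcal E_{s,t}\|_p.$$
Proposition 8 with $U=I$ shows that $a$ is finite. Proposition 8 with $U=U_\tau$, inserted in (19), gives $a\le C+C\eta a$, with $C$ independent of $\eta$. Take $\eta=1/(2C)$. ∎

**Proof of Theorem 1(c) and (d).** For (c), put $e=m-\bar m$, $x=X-\bar m$ and $\tilde V=V$. Let $\nu$ be the sampling noise in the ensemble mean. Its conditional covariance, or covariance rate, is $\Sigma/(N+1)$. For (d), put $e=\xi^i-\bar\xi^i$, $x=X-\bar\xi^i$, $\tilde V=V-V^i$ and $\nu=0$.

By (5), $X_t-\bar m_t$ differs from an $\mathcal N(0,\bar P_t)$ vector by at most $C\epsilon$. Also $\operatorname{tr}\Sigma_t\le Cru_t^2$. Using (7), (15) and Lemma 5, and increasing $C_p$, we obtain the following bounds in $L^{4p}$, uniformly in $t$ and up to a factor $C_p$:
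$$|x_t|\lesssim\sqrt r,\qquad|\Delta_t|\lesssim\alpha,\qquad |e_0|+|\Delta_t|_F+\sqrt{\operatorname{tr}\Sigma_t/N}\lesssim\alpha\sqrt r.\tag{20}$$

In discrete time, (18) gives
$$e_{t+1}=F(P_t)\big[e_t+\Delta_t\tilde H(Hx_t+\tilde V_t)\big]+\nu_t+\pi_{t+1},\qquad|\pi_{t+1}|\le\epsilon.\tag{21}$$
The Gaussian vector $\tilde V_t$ is independent of $\Delta_t$. By (20), the terms $\Delta_t\tilde H(Hx_t+\tilde V_t)$ and $\nu_t+\pi_{t+1}$ thus have $L^{2p}$ norm at most $C_p\alpha\sqrt r$. Solve (21) by variation of constants. Hölder's inequality and (a) in $L^{2p}$ give $\|e_t\|_p\le C_p\alpha\sqrt r$.

In continuous time,
$$de=\big(F(P)e+\Delta Sx\big)dt+d\mathcal M,\qquad d\mathcal M=\Delta H'\,d\tilde V+d\nu.$$
Put $o_t=\int_0^te^{-(t-\tau)}d\mathcal M_\tau$. The vector BDG inequality, whose constant does not depend on the dimension, and (20) give $\|o_t\|_{4p}\le C_p\alpha\sqrt r$. The process $e-o$ solves an ordinary differential equation, so
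$$e_t=o_t+\mathcal E_{0,t}e_0+\int_0^t\mathcal E_{\tau,t}\big[\Delta_\tau Sx_\tau+(F(P_\tau)+I)o_\tau\big]\,d\tau .$$
Since $|F(P_\tau)+I|\le Cu_\tau$, Hölder's inequality and (a) again give the claim. ∎

## 6. Proof of Theorem 2

Let $\bar m_t$ be the output of the linear Kalman recursion fed with the observations of (1). We first compare it with the true filter. Related time-uniform perturbation bounds, under different hypotheses, appear in [11]. Our proof uses a sequential coupling in the manner of Marton [16], together with Talagrand's inequality [17]:
$$\mathcal W_2^2\big(\mu,\mathcal N(0,\Omega)\big)\le2|\Omega|\,\mathrm{KL}\big(\mu\,\|\,\mathcal N(0,\Omega)\big).$$
Here $\mathcal W_2$ is the quadratic Wasserstein distance.

**Lemma 9.** *Under (A),* $\ \sup_t\mathbb E\,\mathcal W_2^2\big(\mu_t,\mathcal N(\bar m_t,\bar P_t)\big)\le C\epsilon^2$.

*Proof.* Fix $t$. Put $\omega_{-1}=X_0$ and
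$$\omega_j=\big(W_j+f_j(X_j),\ V_j+h_j(X_j)\big)\qquad(0\le j<t).$$
The signal and observations are the same linear functions of $\omega$ as in the linear model. Let $\mathbb P$ and $\mathbb Q$ be the laws of $\omega$ in the nonlinear and linear models. These laws are equivalent.

For $-1\le j\le t$, let $\mathcal G_j$ be generated by $Y_0,\dots,Y_{t-1}$ and by the $\omega_i$ with $i<j$. For $j<t$ put
$$a_j=\mathbb E_{\mathbb Q}[X_t\mid\mathcal G_{j+1}]-\mathbb E_{\mathbb Q}[X_t\mid\mathcal G_j],\qquad\text{so that}\qquad X_t=\bar m_t+\sum_{j=-1}^{t-1}a_j .$$
Under $\mathbb Q$, the vector $a_j$ is independent of $\mathcal G_j$ and has law $\mathcal N(0,\Omega_j)$, where
$$\Omega_{-1}=\bar P_t-\phi_{0,t}(0),\qquad \Omega_j=\phi_{j,t}(0)-\phi_{j+1,t}(0)\quad(j\ge0).$$
This is because, for $j\ge0$, the $\omega_i$ with $i<j$ determine $X_j$. We have $\sum_j\Omega_j=\bar P_t$. By (2) and (5), $|\Omega_j|\le Ce^{-c(t-j)}$.

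Under $\mathbb P$, each $\omega_i$ with $i\ge0$ is, given its past, a standard Gaussian shifted by at most $\sqrt2\,\epsilon$. The chain rule for relative entropy gives
$$\mathbb E_{\mathbb P}\,\mathrm{KL}\big(\mathbb P(\cdot|\mathcal G_j)\,\|\,\mathbb Q(\cdot|\mathcal G_j)\big)\le\mathbb E_{\mathbb P}\,\mathrm{KL}\big(\mathbb P(\cdot|\omega_{<j})\,\|\,\mathbb Q(\cdot|\omega_{<j})\big)\le(t-j)\epsilon^2 .$$

Now work under $\mathbb P$. Apply Talagrand's inequality to the conditional law of $a_j$ given $\mathcal G_j$, and choose optimal couplings measurably. This produces a vector $\tilde a_j$, measurable with respect to $\mathcal G_{j+1}$ and a fresh independent uniform variable. Its conditional law given $\mathcal G_j$ is $\mathcal N(0,\Omega_j)$, and
$$\|a_j-\tilde a_j\|_2^2\le2|\Omega_j|(t-j)\epsilon^2.$$

Each $\tilde a_j$ is independent of the $\sigma$-field generated by $\mathcal G_j$ and the earlier $\tilde a_i$. So, given the observations, $\bar m_t+\sum_j\tilde a_j$ has law $\mathcal N(\bar m_t,\bar P_t)$. Its $L^2$ distance from $X_t$ is at most $C\epsilon\sum_{k\ge1}\sqrt k\,e^{-ck}\le C\epsilon$. ∎

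To treat the particles, augment each state $x$ to $(x,h_t(x))$ and use the coefficients
$$\mathbf A=\begin{pmatrix}A&0\\0&0\end{pmatrix},\qquad\mathbf B=\begin{pmatrix}B\\0\end{pmatrix},\qquad\mathbf H=\begin{pmatrix}H&I\end{pmatrix},\qquad\bar{\mathbf P}_0=\begin{pmatrix}\bar P_0&0\\0&0\end{pmatrix}.$$
Padding $T$ and $\tilde T$ with zeros shows that (A) holds with a constant depending only on $\Lambda$. The effective dimension is unchanged.

The augmented signal and EnKF are exactly those of this linear model, with added perturbations of the form $(Bf,h)$ and of norm at most $(\Lambda+1)\epsilon$. The augmented Kalman mean and mean-field particles are $(\bar m,0)$ and $(\bar\xi^i,0)$. Section 5 therefore gives
$$\|m_t-\bar m_t\|_2+\|\xi^i_t-\bar\xi^i_t\|_2\le C\alpha\sqrt r.$$

Given the observations, the $\bar\xi_t^i$ are independent $\mathcal N(\bar m_t,\bar P_t)$ variables. By the Gaussian Poincaré inequality, the average of the $\varphi(\bar\xi^i_t)$ has conditional variance at most $|\bar P_t|/(N+1)$. Lemma 9 and the triangle inequality complete the proof. ∎

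## 7. Proof of Proposition 3

**(i)** We use the Hautus test. Let $\lambda$ be an eigenvalue of $A$ with $|\lambda|\ge1$, respectively $\operatorname{Re}\lambda\ge0$.

If $Ax=\lambda x$ and $Hx=0$ for some $x\ne0$, then $F(P_t)x=\lambda x$ for all $t$.

If $y^*A=\lambda y^*$ and $y^*B=0$ for some $y\ne0$, then (8) or (9) shows that $e^{-at}y^*P_ty$ is a nonnegative supermartingale for large $a$. It starts at zero. Hence $y^*P_t=0$ and $y^*F(P_t)=\lambda y^*$ for all $t$.

In both cases $|\mathcal E_{0,t}|\ge1$ for all $t$.

**(ii)** The deviations $\xi^i-m$ evolve autonomously, driven by the sampling noises. Therefore $m_t-X_t=-\mathcal E_{0,t}(X_0-\bar m_0)+\vartheta_t$, where $(\mathcal E_{0,t},\vartheta_t)$ is independent of $X_0$. By the arithmetic–geometric mean inequality and Jensen's inequality,
$$\mathbb E|m_t-X_t|^2\ge\mathbb E|\mathcal E_{0,t}|_F^2\ge d\exp\big(\tfrac2d\,\mathbb E\log\det\mathcal E_{0,t}\big).$$
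It suffices to show that $\mathbb E\log\det\mathcal E_{0,t}\ge td/4$. We use $\operatorname{rank}P_t\le N\le d/10$.

In discrete time, $\Phi(P)\preceq5I$, so $\mathbb E\operatorname{tr}P_t\le5d$. By concavity,
$$\mathbb E\log\det F(P_t)\ge d\log2-N\log(1+5d/N)\ge d\big(\log2-\tfrac1{10}\log51\big)>d/4 .$$

In continuous time, put $a=t^{-1}\int_0^t\mathbb E\operatorname{tr}P_\tau\,d\tau$, which is finite. Take traces in (8), localize, and use $(\operatorname{tr}P)^2\le N\operatorname{tr}P^2$. For $t\ge1$ this gives $a^2/N\le2a+2d$. Hence $a\le N+\sqrt{N^2+2Nd}<3d/4$, and $\mathbb E\log\det\mathcal E_{0,t}=t(d-a)\ge td/4$.

**(iii)** Let $t\ge1$ and condition on $\mathcal F_{t-1}$. In (9), the quadratic term $N^{-1}\Xi\Xi'-\Sigma$ is orthogonal in $L^2$ to the remaining terms of $\Delta_t$. Since $\Sigma\succeq I$,
$$\mathbb E|\Delta_t|_F^2\ge\mathbb E\big[(\operatorname{tr}\Sigma)^2+\operatorname{tr}\Sigma^2\big]/N\ge d^2/N,\qquad\text{and so}\qquad\mathbb E|\Delta_t|^2\ge d/N .$$

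In (21), the term containing $V_t$ is orthogonal to the others. Here $F(P)=2(I+P)^{-1}$ and $\tilde H\succeq I/6$, so
$$\|m_{t+1}-\bar m_{t+1}\|_2\ge\tfrac13\big\||(I+P_t)^{-1}\Delta_t|_F\big\|_2.$$
Finally, the Cauchy–Schwarz inequality and Theorem 1(b) with $p=4$ give
$$\frac{d^2}N\le\big\|(1+|P_t|)\,|\Delta_t|_F\big\|_2\,\big\||(I+P_t)^{-1}\Delta_t|_F\big\|_2\le\frac{Cd}{\sqrt N}\,\|m_{t+1}-\bar m_{t+1}\|_2 .\qquad∎$$
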